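# Covering graphs online under general vertex arrivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertices of a graph arrive one by one, and an algorithm must maintain a vertex cover from which no vertex is ever removed. We show that the best competitive ratio of a randomized algorithm on graphs with $n$ vertices is $2-(\log n)^{-\Theta(1)}$. In particular, no constant below $2$ is achievable, even with unlimited running time and even on bipartite graphs whose sides are not announced. The best previous lower bound was $1.824$. For bipartite graphs with announced sides, and for fractional covers in general graphs, we show that the $1.901$-competitive algorithm of Wang and Wong is best possible. Our main tool is the conditional probability that a vertex belongs to the optimal cover.

## 1 Introduction

In an online covering problem, constraints appear over time and must be satisfied by irrevocable purchases. A purchase that looks reasonable when it is made may be of no use to the optimal solution of the final instance. Competitive analysis measures the cost of such mistakes. For many of these problems, starting with ski rental, randomization reduces this cost substantially.

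We consider *online vertex cover under general vertex arrivals*. The vertices of an unknown graph are presented one at a time, each with its edges to earlier vertices. After every arrival, the algorithm must hold a vertex cover of the graph seen so far. It may add old and new vertices to the cover, but it may not remove any. Its cost is the size of the final cover. For example, think of a growing network in which each link needs a permanent monitor at one of its ends.

Taking both endpoints of every uncovered edge is $2$-competitive. Wang and Wong [17] obtained the ratio $\Gamma\approx1.901$ for the fractional relaxation. They also obtained it for randomized algorithms on *labelled* bipartite graphs, in which each vertex announces its side on arrival. They proved a lower bound of $1.753$, which Lu [12] recently raised to $1+\sqrt e/2\approx1.824$. Two questions remained open (see the discussion in [12]):

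1. Can a randomized integral algorithm beat $2$ on general graphs?
2. Is $\Gamma$ optimal in the two settings where it is attained?

**Our contribution.** Our main result answers the first question. Let $\rho(n)$ be the best competitive ratio of a randomized integral algorithm on graphs with at most $n$ vertices. We prove
$$2-O\!\left(\frac{\log\log n}{\log n}\right)\;\le\;\rho(n)\;\le\;2-\Omega\!\left(\frac1{\log^4 n}\right).$$
Thus the optimal constant is $2$, and it is approached at a polylogarithmic rate. We do not determine the exact exponent of the logarithm. The lower bound (Section 2) uses only bipartite graphs. The upper bound (Section 3) is information-theoretic: the algorithm knows $n$, and we do not claim that it is efficient.

The starting point is an idea of Bampis, Dürr, Erlebach, de Lima, Megow and Schlöter [2] from explorable stochastic uncertainty. They bound the expected optimum through the probability $p_v$ that a vertex $v$ is mandatory. Their algorithm takes the vertices whose probability exceeds a threshold, and it treats the half-integral part of the remaining vertex cover instance separately.

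We let $p_v$ be the probability that $v$ belongs to the optimal cover, given the graph seen so far. This quantity is a martingale, so a maximal inequality controls the cost of a threshold rule. Vertices with $p_v\approx\frac12$ again need separate treatment. The minimax theorem then removes the distributional assumption.

The same vertex-by-vertex accounting answers the second question (Section 4). We let the probabilities follow a random walk and choose vertex multiplicities by duality. Any competitive algorithm then yields a rule that depends only on $p_v$, and no such rule beats $\Gamma$.

**Related work.** If only one side of a bipartite graph arrives online, the optimal ratio is $e/(e-1)$, as for ski rental [10, 17]. Under edge arrivals, Tang and Zhang [15] showed that $2$ is optimal even for fractional covers. That result does not carry over to vertex arrivals, where fractional covers achieve $\Gamma<2$. Edge arrivals on forests are studied in [4]. Tang [14] proved that $1/\Gamma$ is optimal for fractional matching under general vertex arrivals, but hardness for matching does not automatically transfer to covers [12, 15].

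Offline, the Unique Games Conjecture excludes efficient algorithms with a constant ratio below $2$ [11]. This does not constrain online algorithms with unlimited time. Our lower bound shows that these cannot even match the polynomial-time offline ratio $2-\Theta(1/\sqrt{\log n})$ of Karakostas [9].

Several of our ingredients have precedents. Thresholds on the probability of belonging to an optimal cover also appear in stochastic vertex cover [6], and such probabilities are combined with the minimax theorem in communication protocols [7]. Joining bipartite components with conflicting orientations is familiar from online colouring [8, 16]. We use ball growing, as in [3, 13], and sampling at geometric scales, as in [5]. Growing complete bipartite graphs are the hard instances of [12, 17], and duality is used for online lower bounds in [1].

## 2 Definitions and preliminary results

We first fix the model and introduce the probabilities used by our algorithm. We then prove the lower bound for general graphs.

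**Definitions.** Vertices are named $1,2,\dots$ in order of arrival, so vertex $v$ arrives at time $v$. An *integral* algorithm maintains an increasing sequence of vertex covers. A *fractional* algorithm maintains nondecreasing values $x_v\in[0,1]$ with $x_u+x_v\ge1$ for each revealed edge $uv$, and it pays $\sum_v x_v$.

We write $\mathrm{ALG}$ for the final cost and $\mathrm{OPT}$ for the size of a minimum vertex cover. An algorithm is *$\rho$-competitive* if $\mathbb E[\mathrm{ALG}]\le\rho\cdot\mathrm{OPT}$ on every instance. The instance is fixed before the algorithm makes its random choices. Both of our lower bounds remain valid if an additive constant is allowed.

**Lemma 2.1.** *Suppose that for every distribution on instances with exactly $n$ vertices there is an integral algorithm, possibly randomized and dependent on the distribution, with $\mathbb E[\mathrm{ALG}]\le\rho\,\mathbb E[\mathrm{OPT}]$. Then $\rho(n)\le\rho$.*

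*Proof.* There are finitely many such instances and finitely many deterministic algorithms for them. Apply the minimax theorem to the game with payoff $\mathrm{ALG}-\rho\cdot\mathrm{OPT}$. It gives a distribution on algorithms whose expected payoff is at most $0$ on every instance. A shorter instance can be padded with isolated vertices, which leaves $\mathrm{OPT}$ unchanged and does not decrease $\mathrm{ALG}$. ∎

**Probability to be in the optimal cover.** Fix a distribution on instances with $n$ vertices, and fix a minimum vertex cover of each instance. Let $Z_v\in\{0,1\}$ indicate whether $v$ belongs to this cover. Let $\mathcal F_t$ be the information revealed by the first $t$ arrivals. Define
$$p_v(t)=\mathbb P[Z_v=1\mid\mathcal F_t],\qquad \mu_v(t)=1-2p_v(t).$$
Both are martingales in $t$, and
$$\mathbb E[\mathrm{OPT}]=\sum_v\mathbb E[p_v(v)].\tag{1}$$
If the edge $uv$ has been revealed by time $t$, then $Z_u+Z_v\ge1$ holds in every continuation. Therefore
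$$\mathbb P[Z_u=Z_v\mid\mathcal F_t]=p_u(t)+p_v(t)-1,\qquad \mu_u(t)+\mu_v(t)\le0.\tag{2}$$
We use Ville's maximal inequality: for a nonnegative martingale $W$ and $\lambda>0$,
$$\mathbb P\Big[\max_{t\ge s}W(t)\ge\lambda\;\Big|\;\mathcal F_s\Big]\le W(s)/\lambda.\tag{3}$$

**General lower bound.** The vertices outside the cover form an independent set. We keep this set small by repeatedly joining components with random orientations.

**Theorem 2.2.** *For every integer $L\ge2$, every randomized integral algorithm has competitive ratio at least $2-3/L$ on unlabelled bipartite graphs with at most $L^{4L}$ vertices. Hence $\rho(n)\ge2-O(\log\log n/\log n)$.*

*Proof.* Let $K=L^4$. A *block* of height $1$ is a single edge, with one left and one right vertex. A block of height $h\ge2$ is presented as follows.

1. Present $K$ disjoint blocks of height $h-1$, one after another.
2. For each of them, toss an independent fair coin to decide whether its two sides exchange names.
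3. Present $K^{h-1}$ new left and $K^{h-1}$ new right vertices. Each is adjacent to all earlier vertices on the opposite side of this block.

Each side of a block of height $h$ has $hK^{h-1}$ vertices. The instance is a block of height $L$. It has $2LK^{L-1}\le L^{4L}$ vertices, and $\mathrm{OPT}\le LK^{L-1}$.

Fix the random choices of the algorithm. Consider a block of height $h$ just after its last vertex has been processed. Let $\ell$ and $r$ be the numbers of its left and right vertices outside the cover, and put
$$S=\frac{\ell+r}{K^{h-1}},\qquad D=\frac{\ell-r}{K^{h-1}}.$$
Note that $|D|\le L$. We show by induction that every block of height $h$ satisfies $\mathbb E[(S-2)^+]\le(h-1)/L$. For $h=1$ this holds because $S\le1$.

For $h\ge2$, let $S_i,D_i$ be the values of the $K$ sub-blocks, and let $\xi_i\in\{\pm1\}$ be the coins of Step 2. Put $\bar S=\frac1K\sum_iS_i$ and $\bar D=\frac1K\sum_i\xi_iD_i$. The coins are tossed after all $D_i$ are determined, so
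$$\mathbb E|\bar D|\le\big(\mathbb E[\bar D^2]\big)^{1/2}\le L/\sqrt K=1/L.$$

The cover only grows. So if all new vertices are in the cover, then $S\le\bar S$. Otherwise some new vertex is outside the cover, and the whole opposite side must be in it. In that case
$$S\le\frac{\bar S+|\bar D|}2+1\le\max\{\bar S,\;|\bar D|+2\}.$$
In both cases,
$$(S-2)^+\le\frac1K\sum_i(S_i-2)^++|\bar D|,$$
which completes the induction.

For the whole instance we get $\mathbb E[S]\le3$, and thus $\mathbb E[\mathrm{ALG}]\ge(2L-3)K^{L-1}$. After averaging over the algorithm's random choices, some fixed instance has at least this expected cost. ∎

## 3 A threshold algorithm for general graphs

We fix a distribution on instances with $n\ge2$ vertices. When $v$ arrives, our algorithm either adds $v$ to the cover or *spares* it. Sparing $v$ means leaving it out and adding all its earlier neighbours. A spared vertex enters the cover only if a later neighbour is spared.

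### 3.1 The algorithm

Suppose we spare $v$ exactly when $\mu_v(v)\ge\theta$. By (2) and (3), a spared vertex then ends up in the cover with probability at most $2p_v(v)/(1+\theta)$. So a positive threshold $\theta$ improves on the factor $2$ for spared vertices, at the expense of those with $0<\mu_v(v)<\theta$. We randomize $\theta$ to make this loss small, and we recover it with a second rule.

Set
$$N=\lceil\log_2n\rceil,\qquad\Delta=\frac1{16N},\qquad\gamma=\frac{\Delta^2}{32},\qquad\eta=2\gamma^2.$$
Let $x_0\in(0,1)$ solve $\sqrt{x_0}=\gamma(1-x_0)$, so that $x_0\le\gamma^2$. The threshold $\theta\in[x_0,\frac12]$ has the distribution
$$\mathbb P[\theta>x]=\frac{\gamma(1-x)}{\sqrt x}\quad\text{for }x_0\le x<\tfrac12,\qquad\mathbb P[\theta=\tfrac12]=\frac\gamma{\sqrt2}.\tag{4}$$

The second rule uses correlations between vertices. A *literal* is one of the $2n$ random variables $Z_1,1-Z_1,\dots,Z_n,1-Z_n$, counted with multiplicity. For a literal $a$, let
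$$d_t(v,a)=\mathbb P[Z_v\ne a\mid\mathcal F_t].$$

> **Algorithm 1.** Before the first arrival, choose independently:
> - $\theta$ according to (4);
> - $i$ uniformly from $\{0,\dots,2N-1\}$, and set $r=2i\Delta$;
> - $j$ uniformly from $\{0,\dots,N\}$.
>
> Then make each literal a *centre* independently with probability $2^{-j-2}$.
>
> When $v$ arrives, call it *anchored* if some centre $a$ has $d_v(v,a)\le r$ and no centre $b$ has $1-d_v(v,b)\le r+2\Delta$. Spare $v$ if
>
> (a) $\mu_v(v)\ge\theta$, or
>
> (b) $\theta=\frac12$, $\mu_v(v)\ge-\eta$, and $v$ is anchored.
>
> Otherwise, add $v$ to the cover.

The algorithm always maintains a vertex cover, and $r+2\Delta\le\frac14$. Its random choices are independent of the input, so conditioning on them preserves all our martingales.

### 3.2 Analysis

**Theorem 3.1.** *Algorithm 1 satisfies $\mathbb E[\mathrm{ALG}]\le(2-2\gamma^2)\,\mathbb E[\mathrm{OPT}]$. Hence $\rho(n)\le2-2^{-25}\lceil\log_2n\rceil^{-4}$.*

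In the rest of this section we fix a vertex $u$, condition on $\mathcal F_u$, and write $\mu=\mu_u(u)$. We first show that $u$ has a reasonable chance of being anchored, and that its anchor protects it from later neighbours.

**Lemma 3.2.** *Vertex $u$ is anchored with probability at least $\Delta/5$, independently of $\theta$.*

*Proof.* For $0\le l\le2N$, let $b_l$ be the number of literals $a$ with $d_u(u,a)\le2l\Delta$. The literal $Z_u$ is always counted. A literal and its complement are never both counted, because $4N\Delta=\frac14$. Thus
$$1\le b_0\le\dots\le b_{2N}\le n\le2^N.$$
So at most $N$ indices $l$ have $b_{l+1}>2b_l$. With probability at least $\frac1{2(N+1)}$, the choices of $i$ and $j$ therefore satisfy
$$b_{i+1}\le2b_i\qquad\text{and}\qquad2^{j-1}<b_i\le2^j.$$

Assume this is the case. One of the $b_i$ literals with $d_u(u,a)\le r$ is a centre with probability at least $1-e^{-1/8}\ge\frac19$. By complementation, exactly $b_{i+1}$ literals $b$ have $1-d_u(u,b)\le r+2\Delta$. None of these is a centre with probability at least $1-b_{i+1}2^{-j-2}\ge\frac12$.

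The two sets of literals are disjoint, so the two events are independent. Altogether, $u$ is anchored with probability at least $\frac1{36(N+1)}\ge\frac1{72N}\ge\frac\Delta5$. The definition of being anchored does not involve $\theta$. ∎

**Lemma 3.3.** *Fix random choices of the algorithm for which $u$ satisfies rule (b). Then $u$ stays outside the cover with probability at least $\Delta/2$.*

*Proof.* Let $a$ be a centre with $d_u(u,a)\le r$. Consider the nonnegative martingale
$$W(t)=p_u(t)+d_t(u,a),\qquad t\ge u.$$
It starts at $W(u)\le\frac12+\frac\eta2+r$. Put $\lambda=\frac12+r+\Delta<\frac34$. By (3) and $\eta\le\Delta$, we have $W(t)<\lambda$ for all $t\ge u$ with probability at least $(\Delta-\eta/2)/\lambda\ge\Delta/2$.

Assume this event, and let $v$ be a later neighbour of $u$. We show that $v$ is not spared. By (2), $p_v(v)\ge1-W(v)>\frac14$. Hence $\mu_v(v)<\frac12=\theta$, and rule (a) does not apply.

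Rule (b) requires $p_v(v)\le\frac12+\frac\eta2$. If this holds, then (2) gives
$$\begin{aligned}1-d_v(v,a)&\le\mathbb P[Z_v=Z_u\mid\mathcal F_v]+\mathbb P[Z_u\ne a\mid\mathcal F_v]\\&=p_v(v)-1+W(v)\;\le\;r+\Delta+\tfrac\eta2\;\le\;r+2\Delta.\end{aligned}$$
So the centre $a$ prevents $v$ from being anchored, and rule (b) does not apply either. ∎

*Proof of Theorem 3.1.* Let $\pi$ be the probability that $u$ is in the final cover. We show that
$$\pi\le(1-\gamma^2)(1-\mu)=(2-2\gamma^2)\,p_u(u).\tag{5}$$
Taking expectations, summing over $u$ and using (1) proves the first claim. The second claim then follows from Lemma 2.1.

We need three estimates. First, if $\mu\ge-\eta$, then Lemmas 3.2 and 3.3 give
$$\mathbb P\big[\theta=\tfrac12\text{ and }u\text{ stays outside the cover}\big]\ge\frac\gamma{\sqrt2}\cdot\frac\Delta5\cdot\frac\Delta2\ge2\gamma^2.\tag{6}$$

Second, fix a threshold with $\theta<\frac12$ and $\theta\le\mu$. Then $u$ is spared. A later neighbour $v$ is spared only if $\mu_v(v)\ge\theta$, which by (2) implies $1-\mu_u(v)\ge1+\theta$. By (3),
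$$\mathbb P[u\text{ is in the final cover}\mid\theta]\le\frac{1-\mu}{1+\theta}.\tag{7}$$

Third, the density of $\theta$ on $(x_0,\frac12)$ is $\gamma(1+x)/(2x^{3/2})$. Hence, for $x_0\le y\le\frac12$,
$$\mathbb E\Big[\frac{\mathbf 1_{\theta<y}}{1+\theta}\Big]=\mathbb P[\theta<y]-\int_{x_0}^y\frac{\gamma\,dx}{2\sqrt x}\le\mathbb P[\theta<y]-\gamma\sqrt y+\gamma^2.\tag{8}$$

We now distinguish four cases.

*Case $\mu<-\eta$.* Here $(1-\gamma^2)(1-\mu)\ge(1-\gamma^2)(1+2\gamma^2)\ge1$, so (5) holds.

*Case $-\eta\le\mu<x_0$.* By (6) and $\mu\le\gamma^2$,
$$\pi\le1-2\gamma^2\le(1-\gamma^2)^2\le(1-\gamma^2)(1-\mu).$$

*Case $x_0\le\mu<\frac12$.* Let $\tau=\mathbb P[\theta>\mu]$. By (4), $\tau/(1-\mu)=\tau+\gamma\sqrt\mu$. Combining (6), (7) and (8),
$$\frac\pi{1-\mu}\le\big(1-\tau-\gamma\sqrt\mu+\gamma^2\big)+\frac{\tau-2\gamma^2}{1-\mu}\le1-\gamma^2.$$

*Case $\mu\ge\frac12$.* Now $u$ is spared for every $\theta$. If $\theta=\frac12$, a later spared neighbour $v$ has $\mu_v(v)\ge-\eta$, and so $1-\mu_u(v)\ge1-\eta$. By (3), this happens with probability at most $(1-\mu)/(1-\eta)\le(1-\mu)(1+2\eta)$. Together with (7) and (8),
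$$\pi\le(1-\mu)\Big(1-\frac\gamma{\sqrt2}+\gamma^2+2\eta\Big)\le(1-\mu)(1-\gamma^2),$$
where the last step uses $6\gamma\le1/\sqrt2$. ∎

## 4 Labelled bipartite graphs and fractional covers: the exact ratio

Let $k\approx1.1997$ be the positive solution of $k=\coth k$. Define
$$H(z)=\Big(z+\frac{k-1}2\Big)^{\frac{k+1}{2k}}\Big(\frac{k+1}2-z\Big)^{\frac{k-1}{2k}},\qquad\Gamma=1+H(1)\approx1.9008.$$
Wang and Wong [17] give a $\Gamma$-competitive fractional algorithm for general graphs. They also show that, on labelled bipartite graphs, every fractional algorithm can be rounded online with no loss in expectation.

**Theorem 4.1.** *No fractional or randomized integral algorithm has competitive ratio less than $\Gamma$, even on labelled complete bipartite graphs.*

Replacing each value by its expectation turns a randomized algorithm into a deterministic fractional one with the same expected cost. So we assume throughout this section that a deterministic fractional $\rho$-competitive algorithm exists.

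### 4.1 From the competitive ratio to a bound for each vertex

Fix an integer $m\ge2$. Let $X_0,X_1,\dots$ be the simple symmetric random walk on $\{0,\dots,m\}$ that starts at a uniformly random position and is absorbed at $0$ and $m$. A *history* $h=(X_0,\dots,X_t)$ is an initial segment of positive probability.

Each history has a left and a right *slot*. The *index* $\iota(s)$ of the left slot is $X_t$, and that of the right slot is $m-X_t$. The number $\iota(s)/m$ plays the role of $p_v$.

A *plan* with horizon $T$ assigns a value $g(s)\in[0,1]$ to each slot up to time $T$, such that the two values of every history sum to at least $1$. For a slot $s$ of a history $h$, and a continuation of $h$ up to time $T$, define
$$Y_s=\max\Big\{g(s),\ \sup_{s'}\big(1-g(s')\big)\Big\}.$$
Here $s'$ ranges over the later slots on the opposite side along this continuation. The plan is *good* if every slot satisfies
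$$\varphi_s(g):=\mathbb E[Y_s\mid h]-\rho\,\iota(s)/m\le0.$$

**Lemma 4.2.** *There is a good plan with infinite horizon.*

*Proof.* First let $T$ be finite, and suppose that no plan is good. The plans form a compact convex set, and each $\varphi_s$ is continuous and convex. So the set of vectors that dominate $(\varphi_s(g))_s$ for some plan $g$ is closed, convex and upward closed, and it does not contain $0$. Separating it from $0$ gives $\lambda_s\ge0$ and $\delta>0$ with
$$\sum_s\lambda_s\varphi_s(g)\ge\delta\qquad\text{for every plan }g.\tag{9}$$
The $\varphi_s$ are bounded. After a small perturbation and scaling, we may therefore assume that $\lambda_s=\mathbb P[h]\,c_s$, where $h$ is the history of $s$ and $c_s$ is a positive integer.

We build a random instance by splitting each slot $s$ on the path of the walk into $c_s$ vertices. In step $t=0,\dots,T$, the vertices of the two slots of $(X_0,\dots,X_t)$ arrive. Each is adjacent to all earlier vertices on the opposite side.

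Let $n_L$ and $n_R$ be the final sizes of the two sides. Either side is a cover, so $\mathrm{OPT}\le\frac{X_T}m n_L+(1-\frac{X_T}m)n_R$. Since $X_t$ is a martingale,
$$\mathbb E[\mathrm{OPT}]\le\sum_s\lambda_s\,\iota(s)/m.$$

Let $g(s)$ be the smallest value that the algorithm holds on a vertex of $s$ at the end of the step in which $s$ arrives. This depends only on the history of $s$. The two slots of a history are completely joined, so $g$ is a plan. By monotonicity and feasibility, every vertex of $s$ has final value at least $Y_s$. Thus (9) gives
$$\mathbb E[\mathrm{ALG}]-\rho\,\mathbb E[\mathrm{OPT}]\ge\delta,$$
a contradiction. Scaling all $c_s$ makes this difference exceed any additive constant.

So good plans exist for all finite horizons, and they remain good when restricted to a shorter horizon. There are countably many slots, so a subsequence of these plans converges at every slot. The limit is good for every finite horizon. By monotone convergence, it is good for the infinite horizon. ∎

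### 4.2 A rule that depends only on the probability

We next remove the dependence on the history. This reduces the theorem to the following inequality, which is proved in Appendix A.

**Lemma 4.3.** *Let $P:(0,1)\to(0,1)$ be measurable, and suppose that*
$$\frac z{P(z)}+\int_0^{1-z}\frac{dy}{1-P(y)}\le\beta\qquad\text{for all }z\in(0,1).$$
*Then $\beta\ge\Gamma$.*

*Proof of Theorem 4.1.* Take the plan $g$ of Lemma 4.2, and define
$$U(i)=\sup\{g(s):\iota(s)=i\},\qquad0\le i\le m.$$
Every index occurs, and the definition of a plan gives
$$U(i)+U(m-i)\ge1.\tag{10}$$

Consider a slot $s$ with index $i$. The indices of the later slots on its side follow the same random walk started at $i$. Call this walk $(I_t)_{t\ge0}$. The opposite slots have indices $m-I_t$, and hence values at most $U(m-I_t)$. We apply $\varphi_s(g)\le0$ to slots with $g(s)$ approaching $U(i)$ and obtain
$$\mathbb E[V\mid I_0=i]\le\rho\,\frac im,\qquad\text{where }V=\max\Big\{U(I_0),\ \max_{t\ge0}\big(1-U(m-I_t)\big)\Big\}.\tag{11}$$
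The term $t=0$ may be included because of (10). Taking $i=0$ shows $U(0)=0$, and then $U(m)=1$ by (10).

For $z\in(0,1)$, let $a(z)$ be the least $i$ with $U(i)\ge z$. The function $a$ is nondecreasing and takes values in $\{1,\dots,m\}$. We claim that
$$a(y)+a(z)\le m+1\qquad\text{whenever }y+z\le1.\tag{12}$$
Otherwise $i=a(z)-1$ would satisfy $m-i<a(y)$. Then $U(i)+U(m-i)<z+y\le1$, contradicting (10).

Now start the walk at $a(z)$, so that $V\ge z$. For $0<y<1-z$, let $b=m+1-a(y)$. By (12), $a(z)\le b\le m$, so the walk reaches $b$ with probability $a(z)/b$. If it does, then $V\ge1-U(a(y)-1)>1-y$. Integrating the tail probabilities of $V$ and using (11) gives
$$z+\int_0^{1-z}\frac{a(z)}{m+1-a(y)}\,dy\le\rho\,\frac{a(z)}m.$$
This is the hypothesis of Lemma 4.3 for $P(z)=a(z)/(m+1)$ and $\beta=\rho(1+1/m)$. Hence $\rho(1+1/m)\ge\Gamma$, and the theorem follows by letting $m\to\infty$. ∎

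## 5 Conclusion

Under general vertex arrivals, the optimal competitive ratio is $2$ for randomized integral vertex covers and $\Gamma\approx1.901$ for fractional ones. On bipartite graphs, the randomized integral ratio is $\Gamma$ if the sides are announced and $2$ if they are not.

Two questions remain. Our bounds on $2-\rho(n)$ differ in the exponent of the logarithm, and we do not know its true value. Also, our algorithm relies on the minimax theorem, and it is open whether a ratio of $2-1/\mathrm{polylog}(n)$ can be achieved online in polynomial time.

## A Appendix for Section 4

### A.1 Proof of Lemma 4.3

Put $f(z)=z(1-P(z))/P(z)>0$. Then $z/P(z)=z+f(z)$ and $1/(1-P(y))=1+y/f(y)$. The hypothesis becomes
$$f(z)+\int_0^{1-z}\frac y{f(y)}\,dy\le\beta-1\qquad\text{for all }z\in(0,1).\tag{13}$$
This is the optimization problem that Wang and Wong [17] solve to tune their algorithm. We need its optimal value over all positive measurable functions, so we give a dual certificate.

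Let $q(t)=t(1-t)+(k^2-1)/4$. The definition of $H$ gives
$$H(z)H(1-z)=q(z),\qquad H'(z)=\frac{(1-z)H(z)}{q(z)}=\frac{1-z}{H(1-z)}.$$
So for $f=H$ the left-hand side of (13) has derivative zero, and it equals $H(1)=\Gamma-1$ for every $z$.

Let $J(y)=\int_0^y t\,q(t)^{-2}\,dt$. Using $q(t)=q(1-t)$ and $\operatorname{artanh}(1/k)=k$, we compute
$$J(1)=8\int_0^1\frac{ds}{(k^2-s^2)^2}=\frac4{k^2(k^2-1)}+\frac{4\operatorname{artanh}(1/k)}{k^3}=\frac4{k^2-1}=\frac1{q(0)}.$$
The functions $J(y)+J(1-y)$ and $1/q(y)$ therefore agree at $0$. Both have derivative $(2y-1)/q(y)^2$, so they are equal.

Define $\Lambda(y)=H(1-y)J(y)$. Then $\Lambda(0)=0$, $\Lambda(1)>0$, and
$$\Lambda'(y)=\frac y{H(y)}\Big(\frac1{q(y)}-J(y)\Big)=\frac{y\,J(1-y)}{H(y)}=\frac{y\,\Lambda(1-y)}{H(y)^2}\ge0.$$

Multiply (13) by $\Lambda'(z)$ and integrate over $z$. All terms are nonnegative, so we may exchange the order of integration:
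$$\begin{aligned}(\beta-1)\Lambda(1)&\ge\int_0^1\Big(\Lambda'(y)f(y)+\frac{y\,\Lambda(1-y)}{f(y)}\Big)dy\\&=\int_0^1\Lambda'(y)\Big(f(y)+\frac{H(y)^2}{f(y)}\Big)dy\;\ge\;2\int_0^1\Lambda'(y)H(y)\,dy.\end{aligned}$$
For $f=H$ and $\beta=\Gamma$, both inequalities are equalities. The last expression therefore equals $(\Gamma-1)\Lambda(1)$, and we conclude that $\beta\ge\Gamma$. ∎
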